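\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\DHe}{D_{\mathrm H}^{\eps}}
\newcommand{\on}{^{\otimes n}}

\title{Second-order asymptotics of the generalized quantum Stein lemma\\ from hockeystick integrals}
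\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the second-order term in the generalized quantum Stein lemma. For every family of alternatives satisfying the Brand\~ao--Plenio axioms, including the separable states, the hypothesis testing relative entropy of $n$ copies lies within $O(\sqrt n)$ of their relative entropy to the family. For almost every state, the correction is Gaussian along a set of blocklengths of density one, and the dispersion is the variance of the gradient of the regularized relative entropy. For a faithful state, the Gaussian expansion around the regularized rate holds if and only if the regularization converges faster than $n^{-1/2}$. Examples show that neither the exceptional states nor the exceptional blocklengths can be removed. The proofs rest on differentiating the representation of relative entropy as an integral over hockeystick divergences.
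\end{abstract}

\section{Introduction and overview}

\paragraph{Stein's lemma to second order.}
Suppose that a finite quantum system is prepared either in a known state $\varrho$ or in an unknown member of a set $\F$. If we may reject $\varrho$ wrongly with probability at most $\eps\in(0,1)$, the best possible performance of a test is measured by
\begin{equation}
\DHe(\varrho|\F)=-\ln\min\Bigl\{\max_{\nu\in\F}\Tr\nu T:\ 0\le T\le\1,\ \Tr\varrho T\ge1-\eps\Bigr\}.
\end{equation}
For independent copies and a single alternative, this quantity grows at the rate of the relative entropy $D(\rho|\sigma)=\Tr\rho(\ln\rho-\ln\sigma)$ \cite{HP,ON}. The tolerance $\eps$ enters at the next order, found by Li \cite{Li} and by Tomamichel and Hayashi \cite{TH}:
\begin{equation}\label{eq:simple}
\DHe(\rho\on|\sigma\on)=nD(\rho|\sigma)+\sqrt{nV(\rho|\sigma)}\,\Phi^{-1}(\eps)+O(\ln n).
\end{equation}
Here $\Phi$ is the standard normal distribution function, and the dispersion $V(\rho|\sigma)$ is the variance of $\ln\rho-\ln\sigma$ in the state $\rho$.

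\paragraph{Correlated alternatives.}
To certify entanglement or another resource, one has to exclude a whole convex set $\F_n$ of states on $n$ copies, and these states may be correlated between the copies. Put
\begin{equation}\label{eq:fn}
f_n(\rho)=\min_{\sigma\in\F_n}D(\rho\on|\sigma),\qquad f(\rho)=\lim_{n\to\infty}\tfrac1nf_n(\rho).
\end{equation}
For the separable states, $f$ is the regularized relative entropy of entanglement. The generalized quantum Stein lemma says that $\DHe(\rho\on|\F_n)=nf(\rho)+o(n)$. It was formulated by Brand\~ao and Plenio \cite{BP} under the axioms in Assumption~\ref{ass}. After a gap was found in their argument \cite{Gap}, it was proved by Hayashi and Yamasaki \cite{HY} and by Lami \cite{Lami}. It has since been extended to more general null hypotheses \cite{MSR,GLHL,SS}, to channels \cite{GJL}, and to arbitrary von Neumann algebras \cite{Gao}.

These results concern the first order. Analogues of \eqref{eq:simple} are known for special alternatives that need no regularization, see for example \cite{HT}. For regularized problems, the best quantitative result we know is due to Fang, Fawzi and Fawzi \cite{FFF}. They assume that the polar sets of the $\F_n$ are closed under tensor products, which excludes the separable states, and they also allow a composite null hypothesis. Their remainder is $O(n^{2/3}\ln n)$, and they point out the contrast with the usual $O(\sqrt n)$. To our knowledge, neither the size nor the form of the second-order term was known under the Brand\~ao--Plenio axioms. The difficulty is that the minimizer in \eqref{eq:fn} is an unknown correlated state, so there is no sum of independent variables to which a central limit theorem could be applied.

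\paragraph{Aims and overview of the article.}
Our first aim is the size of the correction. For every state, every $n$ and every $\eps$, we prove in Thm.~\ref{thm:window} that
\begin{equation}\label{eq:window}
f_n(\rho)-C\sqrt{n\ln(2/\eps)}\ \le\ \DHe(\rho\on|\F_n)\ \le\ f_n(\rho)+C\sqrt{n/(1-\eps)},
\end{equation}
with a constant $C$ that depends only on the smallest eigenvalue of one state in $\F_1$.

Our second aim is its form. The function $f$ is convex, hence differentiable almost everywhere. At a faithful point of differentiability, let $V(\rho)$ be the variance in $\rho$ of the gradient of $f$. The main result, Thm.~\ref{thm:main}, shows that at every such point
\begin{equation}\label{eq:main}
\DHe(\rho\on|\F_n)=f_n(\rho)+\sqrt{nV(\rho)}\,\Phi^{-1}(\eps)+o(\sqrt n)
\end{equation}
along a set of integers of density one. It also characterizes the faithful states at which a Gaussian expansion with leading term $nf(\rho)$ holds along all integers: they are exactly those with $f_n(\rho)=nf(\rho)+o(\sqrt n)$. Differentiability is then automatic. This gives the second-order term for every faithful state under the polar condition of \cite{FFF} (Cor.~\ref{cor:polar}), while \eqref{eq:main} applies to entanglement testing and distillation (Cor.~\ref{cor:ent}).

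The examples in Sec.~\ref{sec:examples} show that the axioms allow no more than this. In \eqref{eq:main}, one cannot replace $f_n$ by $nf$, drop differentiability, or include all blocklengths. We do not decide whether such exceptions occur for the separable states. For states that are not faithful we prove only \eqref{eq:window}.

\paragraph{Hockeystick divergences, connection to the literature.}
Frenkel \cite{Frenkel} expressed the relative entropy as an integral over the hockeystick divergences $\Tr(A-tB)_+$. Correa da Silva, Fr\"ob, Lechner and Sangaletti \cite{CFLS} established this formula on all von Neumann algebras, as did Ko{\ss}mann, Schwonnek, Liu and Cheng \cite{KSLC}. We take from \cite{CFLS} the method of arguing with the Jordan decomposition at each threshold $t$ and then integrating, together with a modular bound on hockeystick divergences. Gao \cite{Gao} has used the integral formula to prove the first-order lemma by a mixing argument.

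We use the \emph{derivatives} of the formula, which are integrals over Neyman--Pearson projections. One of them is the operator layer cake theorem of Cheng and Liu \cite{CL}, whose equivalence with Frenkel's formula is shown in \cite{CGLL}. They turn the optimality condition for the closest alternative $\sigma$ (see e.g.\ \cite{FG}) into a bound on such projections, and this has two consequences. First, an average of Neyman--Pearson tests against $\sigma$ works against the whole family. This is a quantum counterpart of the tests built from the reverse information projection in classical statistics \cite{GHK,LRR}. Second, $\ln\sigma$ changes by only $O(1)$ in mean square when one copy is replaced, so the Efron--Stein inequality \cite{ES} bounds its variance by $O(n)$. Replacement of copies is also central to Lami's blurring \cite{Lami}, and a related regularity property is the Wasserstein continuity proved in \cite{MSR}.

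\paragraph{Proving the Gaussian law.}
In Sec.~\ref{sec:universal} we choose one alternative $\sigma_n$ that is nearly optimal for all tensor power states at once. The expectation values of $\ln\sigma_n$ in these states are then given by $f_n$. Time sharing on about $\sqrt n$ copies shows that $f_n$ is, for most $n$, nearly affine on a neighbourhood of $\rho$ of radius $n^{-1/2}$ (Sec.~\ref{sec:local}). Together with the Efron--Stein bound, this forces $\ln\sigma_n$ to be close to a sum of one-copy observables, and the central limit theorem follows (Sec.~\ref{sec:clt}). Two technical estimates are postponed to Sec.~\ref{sec:technical}.

\paragraph{Notation.}
Throughout, $\M\subset M_d(\mathbb C)$ is a unital ${}^*$-subalgebra, and states are identified with their densities. A state is faithful if its density is invertible, and $S(\rho)=-\Tr\rho\ln\rho$. We write $\{A>B\}$ for the support projection of $(A-B)_+$ and $E_t(A|B)=\Tr(A-tB)_+$, so that $E_t(A|B)=\max_{0\le T\le\1}\Tr(A-tB)T$. We put $\|X\|_\varrho=\|X\varrho^{1/2}\|_2$, with the Hilbert--Schmidt norm. The derivative of the logarithm at $B>0$ is
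\begin{equation}\label{eq:J}
\J_B(X)=\int_0^\infty(B+u)^{-1}X(B+u)^{-1}\dd u .
\end{equation}
This map is positive, symmetric with respect to the trace, and satisfies $\J_B(B)=\1$. In $\M\on$, the operator $X_{(j)}$ is $X\in\M$ acting on the $j$-th factor. In operator identities, the partial trace $\Tr_j\sigma$ is understood to act as the identity on that factor.

\section{Hockeystick divergences and composite alternatives}\label{sec:oneshot}

This section involves no tensor products. We fix a state $\varrho$ and a compact convex set $\F$ of states that contains a faithful state, and we reduce testing against $\F$ to the distribution of one real random variable.

\subsection{Operator integrals}

Our starting point is the following result of \cite{Frenkel}, in the form of \cite[Thm.~3.19]{CFLS}.

\begin{theorem}\label{thm:frenkel}
For $A\ge0$ and $B>0$,
\[
\Tr A(\ln A-\ln B)=\Tr(A-B)+\int_1^\infty\Bigl[\frac1tE_t(A|B)+\frac1{t^2}E_t(B|A)\Bigr]\dd t .
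\]
\end{theorem}

\begin{corollary}[cf.\ \cite{CL,CGLL}]\label{cor:cake}
Let $A\ge0$ and $B>0$, and put $G(A|B)=\int_1^\infty\{A>tB\}\,t^{-1}\dd t$.
\begin{enumerate}
\item \emph{(Layer cake)} $\J_B(A)=\int_0^\infty\{A>tB\}\dd t$.
\item \emph{(Logarithms)} If $A>0$, then $\ln A-\ln B=G(A|B)-G(B|A)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The map $X\mapsto\Tr X_+$ is Lipschitz, and at an invertible selfadjoint $X$ it is differentiable with gradient $\{X>0\}$. The operators $A-tB$ and $B-tA$ are invertible for all but finitely many $t$. Moreover $E_t(A|B)$ vanishes for large $t$, locally uniformly in $A$ and $B$, and so does $E_t(B|A)$ if $A>0$. By dominated convergence we may differentiate Thm.~\ref{thm:frenkel} under the integral. The gradient in $A$ gives (b). The gradient in $B$ gives
\[
\J_B(A)=\1+\int_1^\infty\{A>tB\}\dd t-\int_1^\infty\{B>tA\}\,\frac{\mathrm dt}{t^2}.
\]
Substituting $u=1/t$ turns the last integral into $\1-\int_0^1\{A>uB\}\dd u$, which proves (a).
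\end{proof}

\subsection{Stationary states}

\begin{definition}
Let $c\ge1$. A faithful state $\sigma\in\F$ is \emph{$c$-stationary} for $\varrho$ if $\Tr\varrho\,\J_\sigma(\nu)\le c$ for all $\nu\in\F$.
\end{definition}

\begin{proposition}\label{prop:stat}
Stationary states have the following properties.
\begin{enumerate}
\item \emph{(Existence)} If $\omega$ is a faithful state with $\varrho\le c\,\omega$, then every minimizer of $D(\omega|\cdot)$ on $\F$ is $c$-stationary for $\varrho$. In particular, $2$-stationary states exist.
\item \emph{(Near optimality)} If $\sigma$ is $c$-stationary, then $D(\varrho|\sigma)\le\min_{\nu\in\F}D(\varrho|\nu)+\ln c$.
\item \emph{(Mean square bound)} If $\sigma$ is $c$-stationary, then $\|G(\nu|\sigma)\|_\varrho\le1+\ln c$ for all $\nu\in\F$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) A minimizer $\sigma$ has $D(\omega|\sigma)<\infty$ and is therefore faithful. Differentiating along the segment from $\sigma$ to $\nu$ gives $\Tr\omega\,\J_\sigma(\nu)\le1$. Since $\J_\sigma(\nu)\ge0$, the claim follows. For $c=2$, let $\omega$ be the mean of $\varrho$ and a faithful state.

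(b) The function $X\mapsto\Tr\varrho\ln X$ is concave, so for faithful $\nu\in\F$,
\[
\Tr\varrho\ln(\nu/c)\le\Tr\varrho\ln\sigma+\Tr\varrho\,\J_\sigma(\nu/c-\sigma)\le\Tr\varrho\ln\sigma .
\]
It suffices to consider faithful $\nu$, because $D(\varrho|(1-\lambda)\nu+\lambda\sigma)\le D(\varrho|\nu)-\ln(1-\lambda)$.

(c) Put $p(t)=\Tr\varrho\{\nu>t\sigma\}=\|\{\nu>t\sigma\}\|_\varrho^2\le1$. By Cor.~\ref{cor:cake}(a), stationarity says that $\int_0^\infty p(t)\dd t\le c$. Hence
\[
\|G(\nu|\sigma)\|_\varrho\le\int_1^\infty\sqrt{p(t)}\,\frac{\mathrm dt}t
\le\ln c+\Bigl(\int_c^\infty p(t)\dd t\Bigr)^{1/2}\Bigl(\int_c^\infty\frac{\mathrm dt}{t^2}\Bigr)^{1/2}\le\ln c+1 .\qedhere
\]
\end{proof}

\subsection{Reduction to a single pair of states}

Let $\varrho$ have nonzero eigenvalues $\lambda_1\le\lambda_2\le\dots$ with orthonormal eigenvectors $e_i$, and let a faithful state $\sigma$ have eigenvalues $\mu_j$ with orthonormal eigenvectors $e'_j$. The \emph{log-likelihood} $Y$ of the pair is the random variable that equals $\ln(\lambda_i/\mu_j)$ with probability $\lambda_i|\langle e_i,e'_j\rangle|^2$ \cite{NS}. Thus $\mathrm e^{-Y}$ is distributed according to the spectral measure of the relative modular operator $\Delta_{\sigma,\varrho}$ in the vector $\varrho^{1/2}$. Taking functions of $\varrho$ on its support, we have
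\begin{equation}\label{eq:Y}
\mathbb EY=D(\varrho|\sigma),\qquad
\operatorname{Var}Y=\|\ln\varrho-\ln\sigma-\mathbb EY\|_\varrho^2,\qquad
\mathbb E\,\mathrm e^{zY}=\Tr\varrho^{1+z}\sigma^{-z}.
\end{equation}

\begin{lemma}\label{lem:modular}
For $y\in\mathbb R$ and $t>0$,
\[
\mathbb P(Y\ge y)-t\mathrm e^{-y}\le E_t(\varrho|\sigma)\le\mathbb P(Y>y)+\mathrm e^y/t .
\]
\end{lemma}
\begin{proof}
The modular bound \cite[Prop.~3.8]{CFLS} reads $E_t(\varrho|\sigma)\le\mathbb E\,(1+t\mathrm e^{-Y})^{-1}$, which gives the upper estimate. The lower estimate is Li's construction \cite{Li}. Let $Q_i$ be the spectral projection of $\sigma$ for $[0,\lambda_i\mathrm e^{-y}]$, and let $T$ be the projection onto the span of the vectors $Q_ie_i$. The $Q_i$ increase with $i$, so the Gram--Schmidt procedure applied to these vectors produces at step $i$ either zero or a unit vector in the range of $Q_i$. Hence $\Tr\sigma T\le\sum_i\lambda_i\mathrm e^{-y}=\mathrm e^{-y}$. Since $Q_ie_i$ lies in the range of $T$, we have $\|Te_i\|\ge\|Q_ie_i\|$, and so $\Tr\varrho T\ge\mathbb P(Y\ge y)$.
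\end{proof}

\begin{theorem}\label{thm:oneshot}
Let $\sigma$ be $c$-stationary for $\varrho$, let $Y$ be the log-likelihood of this pair, and let $\delta>0$.
\begin{enumerate}
\item \emph{(Achievability)} If $\mathbb P(Y<y)\le\eps-\delta$, then $\DHe(\varrho|\F)\ge y-\ln(c/\delta)$.
\item \emph{(Converse)} If $\mathbb P(Y\le y)\ge\eps+2\delta$, then $\DHe(\varrho|\F)\le y+2\ln(1/\delta)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Put $t=\delta\mathrm e^y$ and consider the averaged Neyman--Pearson test
\[
T=\frac1t\int_0^t\{\varrho>u\sigma\}\dd u .
\]
For $u\le t$, Lemma~\ref{lem:modular} gives $\Tr\varrho\{\varrho>u\sigma\}\ge E_u(\varrho|\sigma)\ge E_t(\varrho|\sigma)\ge1-\eps$. Thus $T$ is admissible. By Cor.~\ref{cor:cake}(a) we have $tT\le\J_\sigma(\varrho)$, so every $\nu\in\F$ satisfies $t\Tr\nu T\le\Tr\varrho\,\J_\sigma(\nu)\le c$.

(b) Put $t=\mathrm e^y/\delta$. Then $E_t(\varrho|\sigma)\le1-\eps-\delta$ by Lemma~\ref{lem:modular}. Every admissible test therefore satisfies $t\Tr\sigma T\ge\Tr\varrho T-E_t(\varrho|\sigma)\ge\delta$.
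\end{proof}

\section{Fluctuations of the log-likelihood}\label{sec:fluct}

From now on we work under the axioms of \cite{BP}.

\begin{assumption}\label{ass}
Each $\F_n$ is a compact convex set of states on $\M\on$. The family is closed under tensor products, permutations of the factors and partial traces, and $\F_1$ contains a faithful state $\tau$.
\end{assumption}

We denote the smallest eigenvalue of $\tau$ by $\mathrm e^{-\ell}$. Note that $d\le\mathrm e^\ell$.

\begin{lemma}\label{lem:f}
The functions \eqref{eq:fn}, with $f_0=0$, have the following properties.
\begin{enumerate}
\item \emph{(Subadditivity)} $f_{n+m}\le f_n+f_m$ and $0\le f_{n+1}-f_n\le\ell$. In particular $f=\inf_nf_n/n$.
\item \emph{(Time sharing)} The function $f$ is convex, and
\[
f_{n+m}\Bigl(\frac{n\rho_0+m\rho_1}{n+m}\Bigr)\le f_n(\rho_0)+f_m(\rho_1)+2\ell\sqrt m .
\]
\item \emph{(Semicontinuity)} If $m_i\to\infty$ and $\rho_i\to\rho$, then $\limsup_if_{m_i}(\rho_i)/m_i\le f(\rho)$.
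\end{enumerate}
\end{lemma}
\begin{proof}
(a) This follows from closure under tensor products and partial traces, the data processing inequality, and $D(\rho|\tau)\le\ell$.

(b) We follow the usual convexity argument for regularized quantities \cite{DHR}. The state $((1-\lambda)\rho_0+\lambda\rho_1)^{\otimes N}$ is a mixture of permutations of $\rho_0^{\otimes(N-k)}\otimes\rho_1^{\otimes k}$, where $k$ is binomial with parameters $N$ and $\lambda$. Joint convexity of $D$ gives
\[
f_N((1-\lambda)\rho_0+\lambda\rho_1)\le\mathbb E\,[f_{N-k}(\rho_0)+f_k(\rho_1)].
\]
Dividing by $N$ and letting $N\to\infty$ proves convexity. For $N=n+m$ and $\lambda=m/N$, the stated bound follows from (a) and $\mathbb E|k-m|\le\sqrt m$.

(c) By (a), $f_m\le\lceil m/k\rceil f_k$. Each $f_k$ is upper semicontinuous, being an infimum of continuous functions over the faithful states in $\F_k$. Let first $i\to\infty$ and then $k\to\infty$.
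\end{proof}

\subsection{The variance bound}

Given a state $\rho$ on $\M$, regard $\xi=\rho^{1/2}$ as a unit vector for the Hilbert--Schmidt scalar product. Let $q_j$ be the projection of $\M\on$ onto $\xi^\perp$ in the $j$-th factor, and put
\begin{equation}
\mathsf N_\rho=\sum_{j=1}^nq_j,\qquad |X|_\rho=\|\mathsf N_\rho^{1/2}X\xi\on\|_2 .
\end{equation}
The operator $\mathsf N_\rho$ has integer eigenvalues, and its kernel is spanned by $\xi\on$. If $X_j$ acts as the identity on the $j$-th factor, then $q_jX_j\xi\on=0$. With $\varrho=\rho\on$, these two facts give the Efron--Stein inequality
\begin{equation}\label{eq:ES}
\|X-\Tr\varrho X\|_\varrho^2\le|X|_\rho^2\le\sum_{j=1}^n\|X-X_j\|_\varrho^2 .
\end{equation}

\begin{proposition}\label{prop:var}
Let $\sigma\in\F_n$ be $2$-stationary for $\varrho=\rho\on$, with log-likelihood $Y$. Then
\[
|\ln\sigma|_\rho\le(2+3\ell)\sqrt n,\qquad \operatorname{Var}Y\le(4+4\ell)^2n,\qquad 0\le\mathbb EY-f_n(\rho)\le\ln2 .
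\]
\end{proposition}
\begin{proof}
Fix $j$ and put $\nu=(\Tr_j\sigma)\,\tau_{(j)}$, a faithful element of $\F_n$. The operator $d^{-1}\Tr_j\sigma$ is the mean of $d^2$ unitary conjugates of $\sigma$, one of which is $\sigma$ itself. Therefore
\begin{equation}\label{eq:dom}
\sigma\le d\,\Tr_j\sigma\le\mathrm e^{2\ell}\nu .
\end{equation}
So $\{\sigma>t\nu\}=0$ for $t\ge\mathrm e^{2\ell}$, and $\|G(\sigma|\nu)\|\le2\ell$. By Prop.~\ref{prop:stat}(c), $\|G(\nu|\sigma)\|_\varrho\le2$. Since $\ln\nu=\ln\Tr_j\sigma+(\ln\tau)_{(j)}$, Cor.~\ref{cor:cake}(b) yields
\[
\|\ln\sigma-\ln\Tr_j\sigma\|_\varrho\le2+3\ell ,
\]
and the first claim follows from \eqref{eq:ES}.

In the state $\rho$, the observable $-\ln\rho$ exceeds $\ln d+u$ with probability at most $\mathrm e^{-u}$. Hence $\|\ln\rho\|_\rho\le\ell+\sqrt2$. The variance bound follows from \eqref{eq:Y} and from \eqref{eq:ES} applied to $\sum_j(\ln\rho)_{(j)}-\ln\sigma$. The last claim is Prop.~\ref{prop:stat}(b).
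\end{proof}

Combined with Thm.~\ref{thm:oneshot} and Chebyshev's inequality, this already proves the generalized quantum Stein lemma in the form $\DHe=f_n+O(\sqrt n)$. To improve the dependence on small $\eps$, we use an exponential moment bound from Sec.~\ref{sec:moments}.

\begin{theorem}\label{thm:window}
There is a constant $C$, depending only on $\ell$, such that \eqref{eq:window} holds for all states $\rho$, all $n\ge1$ and all $\eps\in(0,1)$.
\end{theorem}
\begin{proof}
Let $Y$ be as in Prop.~\ref{prop:var}. For $y=\mathbb EY+(4+4\ell)\sqrt{2n/(1-\eps)}$, Chebyshev's inequality gives $\mathbb P(Y>y)\le(1-\eps)/2$. The upper bound follows from Thm.~\ref{thm:oneshot}(b) with $\delta=(1-\eps)/4$.

By Prop.~\ref{prop:moments}, $\mathbb E\,\mathrm e^{-s(Y-f_n(\rho))}\le\mathrm e^{C_0s^2n}$ for $0<s\le s_0$. Put $s=\sqrt{\ln(2/\eps)/n}$. If $s\le s_0$, Markov's inequality gives $\mathbb P(Y<f_n(\rho)-(1+C_0)sn)\le\eps/2$. The lower bound then follows from Thm.~\ref{thm:oneshot}(a) with $\delta=\eps/2$, since $\ln(4/\eps)\le2s^2n\le2s_0sn$. If $s>s_0$, it follows from $\DHe\ge0$ and $f_n\le\ell n\le(\ell/s_0)sn$.
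\end{proof}

In particular, every type II exponent $r<f(\rho)$ is achieved with type I error at most $2\exp[-n(f(\rho)-r)^2/C^2]$.

\subsection{A universal alternative}\label{sec:universal}

The state in Prop.~\ref{prop:var} depends on $\rho$. The postselection technique \cite{CKR} removes this dependence at a logarithmic cost.

\begin{lemma}\label{lem:universal}
Put $c_n=(n+1)^{d^2}$. There are permutation invariant states $\sigma_n\in\F_n$ that are $c_n$-stationary for $\rho\on$, simultaneously for all $\rho$. Uniformly in $\rho$, the operators $K_n=-\ln\sigma_n$ satisfy:
\begin{enumerate}
\item \emph{(Expectation)} $\Tr\rho\on K_n=f_n(\rho)+nS(\rho)+O(\ln n)$.
\item \emph{(Regularity)} There is an operator $K_n'$, depending on $\rho$, such that $\|K_n-K_n'\|_{\rho\on}=O(\ln n)$ and $|K'_n|_\rho=O(\sqrt n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $n$-th tensor power of any pure state on $\mathbb C^d\otimes\mathbb C^d$ is dominated by the projection onto the symmetric subspace, whose rank is at most $c_n$. Normalize this projection, and apply to each copy the partial trace followed by the trace preserving conditional expectation onto $\M$. The result is a permutation invariant state $\omega_n$ with $\rho\on\le c_n\omega_n$ for all $\rho$. In particular $\omega_n$ is faithful. Let $\sigma_n$ minimize $D(\omega_n|\cdot)$ on $\F_n$; by convexity, we may take it permutation invariant. Stationarity and (a) follow from Prop.~\ref{prop:stat}(a,b).

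For (b), let $\sigma$ be $2$-stationary for $\rho\on$ and put $K_n'=-\ln\sigma$. By Cor.~\ref{cor:cake}(b),
\[
K_n-K_n'=G(\sigma|\sigma_n)-G(\sigma_n|\sigma).
\]
Prop.~\ref{prop:stat}(c) applies to both terms and gives $\|K_n-K'_n\|_{\rho\on}\le2+\ln(2c_n)$. The bound on $|K_n'|_\rho$ is Prop.~\ref{prop:var}.
\end{proof}

\section{The second-order expansion}

In this section $\rho$ is a fixed faithful state, and
\[
b_n=f_n(\rho)-nf(\rho).
\]
This sequence is nonnegative, subadditive and $o(n)$. A sequence of states $\rho_n$ is called \emph{local} if $\rho_n-\rho=O(n^{-1/2})$.

For traceless selfadjoint $x\in\M$, let $f'(\rho;x)$ be the one-sided directional derivative of the convex function $f$. It is sublinear in $x$, and it is linear if and only if $f$ is differentiable at $\rho$. This is the case for Lebesgue almost every $\rho$ \cite[Secs.~23 and 25]{Rock}.

\begin{definition}
If $f$ is differentiable at $\rho$, its \emph{gradient} is the unique selfadjoint $h\in\M$ with $f'(\rho;x)=\Tr hx$ and $\Tr\rho h=0$. The \emph{dispersion} is $V(\rho)=\Tr\rho h^2$.
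\end{definition}

For $\F_n=\{\sigma\on\}$ we have $h=\ln\rho-\ln\sigma-D(\rho|\sigma)$, and we recover the dispersion in \eqref{eq:simple}.

\subsection{Local behaviour of the relative entropy}\label{sec:local}

Convergence of $f_n/n$ does not by itself control $f_n$ at the scale $n^{-1/2}$. We gain this control at blocklengths near which $b_n$ has no steep drop.

\begin{definition}
An infinite set $I\subset\mathbb N$ is \emph{regular} if for every $R\in\mathbb N$, with $m=\lceil R\sqrt n\rceil$,
\[
w_R(n):=n^{-1/2}\max\{b_{n-m}-b_n,\ b_n-b_{n+m},\ 0\}\longrightarrow0\qquad(n\to\infty,\ n\in I).
\]
We put $w_R(n)=0$ for the finitely many $n$ with $m>n$.
\end{definition}

\begin{lemma}\label{lem:density}
There is a regular set of natural density one.
\end{lemma}
\begin{proof}
Fix $R$. For large $N$, put $M=\lceil R\sqrt{2N}\rceil$ and $\gamma=\max_{j\le2M}b_j=o(\sqrt N)$. Subadditivity gives $b_{i+j}\le b_i+\gamma$ for $0\le j\le2M$. For $N\le n<2N$, this implies
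\[
\sqrt n\,w_R(n)\le b_{n-M}-b_{n+M}+2\gamma .
\]
The sum of the right-hand side over these $n$ telescopes, and is at most
\[
2M\max_{j\le2N}b_j+2N\gamma=o(N^{3/2}).
\]
So the Ces\`aro means of $w_R$ tend to zero. The same is then true of $\sum_R2^{-R}\min(1,w_R)$, and a nonnegative sequence with this property tends to zero along a set of density one.
\end{proof}

\begin{proposition}\label{prop:local}
Let $I$ be regular, and let $\rho_n=\rho+x_n/\sqrt n$ be states with $x_n\to x$. Then $\phi_n=[f_n(\rho_n)-f_n(\rho)]/\sqrt n$ satisfies
\[
-f'(\rho;-x)\le\liminf_{n\in I}\phi_n\le\limsup_{n\in I}\phi_n\le f'(\rho;x).
\]
\end{proposition}
\begin{proof}
Take $R$ so large that $\rho\pm x/R$ are faithful, and put $m=\lceil R\sqrt n\rceil$ and $\rho_n^\pm=\rho\pm\sqrt n\,x_n/m$. These are states for large $n$, they converge to $\rho\pm x/R$, and
\[
\rho_n=\frac{(n-m)\rho+m\rho_n^+}{n},\qquad \rho=\frac{n\rho_n+m\rho_n^-}{n+m}.
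\]
Lemma~\ref{lem:f}(b,c) therefore gives
\begin{align*}
f_n(\rho_n)&\le f_{n-m}(\rho)+mf(\rho+x/R)+o(\sqrt n),\\
f_{n+m}(\rho)&\le f_n(\rho_n)+mf(\rho-x/R)+o(\sqrt n).
\end{align*}
Along $I$ we have $f_{n-m}(\rho)\le f_n(\rho)-mf(\rho)+o(\sqrt n)$ and $f_{n+m}(\rho)\ge f_n(\rho)+mf(\rho)-o(\sqrt n)$. Hence
\[
-R\,[f(\rho-x/R)-f(\rho)]-o(1)\le\phi_n\le R\,[f(\rho+x/R)-f(\rho)]+o(1).
\]
Let $n\to\infty$ in $I$, and then $R\to\infty$.
\end{proof}

\begin{proposition}\label{prop:diff}
If $b_n=o(\sqrt n)$, then $\mathbb N$ is regular and $f$ is differentiable at $\rho$.
\end{proposition}
\begin{proof}
Regularity is immediate. Take $x_n=x$ in Prop.~\ref{prop:local}. From $f_n\ge nf$ and $b_n=o(\sqrt n)$ we get $\liminf\phi_n\ge f'(\rho;x)$, so $\phi_n\to f'(\rho;x)$. The same holds for $-x$. Put $\varrho=\rho\on$ and
\[
X_n=(\rho+x/\sqrt n)\on+(\rho-x/\sqrt n)\on-2\varrho .
\]
Since $S$ is smooth near $\rho$, Lemma~\ref{lem:universal}(a) shows that $n^{-1/2}\Tr X_nK_n\to f'(\rho;x)+f'(\rho;-x)$. As $X_n$ is traceless, the Cauchy--Schwarz inequality gives
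\[
|\Tr X_nK_n|\le\|X_n\varrho^{-1/2}\|_2\;\|K_n-\Tr\varrho K_n\|_\varrho .
\]
The second factor is $O(\sqrt n)$ by Lemma~\ref{lem:universal}(b) and \eqref{eq:ES}. With $\chi=\Tr x^2\rho^{-1}$, the square of the first factor equals $2(1+\chi/n)^n+2(1-\chi/n)^n-4$. Consequently
\[
|f'(\rho;x)+f'(\rho;-x)|\le C\sqrt{\cosh\chi-1},
\]
with $C$ independent of $x$. Replace $x$ by $ux$ and let $u\searrow0$. The left-hand side is proportional to $u$ and the right-hand side is $O(u^2)$. So the sublinear function $f'(\rho;\cdot)$ is odd, and hence linear.
\end{proof}

\subsection{A central limit theorem}\label{sec:clt}

\begin{proposition}\label{prop:clt}
Let $f$ be differentiable at $\rho$, let $I$ be regular, and let $Y_n$ be the log-likelihood of $(\rho\on,\sigma_n)$. Along $I$, the variables $[Y_n-f_n(\rho)]/\sqrt n$ converge in distribution to a centred normal variable of variance $V(\rho)$, which may be zero.
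\end{proposition}
\begin{proof}
All limits are taken along $I$. Let $h$ be the gradient, and put
\[
a=h-\ln\rho,\qquad A_n=\frac1{\sqrt n}\sum_{j=1}^na_{(j)},\qquad L_n=\frac{K_n-f_n(\rho)}{\sqrt n}-A_n .
\]
Let $(\rho_n)$ be local. Applying Prop.~\ref{prop:local} along subsequences on which $\sqrt n(\rho_n-\rho)$ converges, we obtain
\[
f_n(\rho_n)=f_n(\rho)+n\Tr\rho_nh+o(\sqrt n).
\]
Also $nS(\rho_n)=-n\Tr\rho_n\ln\rho+O(1)$. By Lemma~\ref{lem:universal}(a), it follows that $\Tr\rho_n\on L_n\to0$. By Lemma~\ref{lem:universal}(b) and $|A_n|_{\rho_n}\le\|a\|$, the operator $L_n$ is within $o(1)$, in the norm $\|\cdot\|_{\rho_n\on}$, of an operator with bounded seminorm $|\cdot|_{\rho_n}$. These are the hypotheses of Lemma~\ref{lem:linear}, which gives
\begin{equation}\label{eq:Lsmall}
\|L_n\|_{\rho_n\on}\to0\qquad\text{for every local sequence }(\rho_n).
\end{equation}

Fix $t\in\mathbb R$ and put $\varrho=\rho\on$. Conjugation by $\mathrm e^{\mathrm isA_n}$ maps $\varrho$ to the $n$-th tensor power of $\rho_{n,s}=\mathrm e^{\mathrm isa/\sqrt n}\rho\,\mathrm e^{-\mathrm isa/\sqrt n}$. Duhamel's formula thus gives
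\[
\|\mathrm e^{\mathrm it(A_n+L_n)}-\mathrm e^{\mathrm itA_n}\|_\varrho\le|t|\max_{|s|\le|t|}\|L_n\|_{\rho_{n,s}\on}.
\]
The maximizing states form a local sequence, so this tends to zero by \eqref{eq:Lsmall}. Using \eqref{eq:Y}, we find
\[
\mathbb E\,\mathrm e^{\mathrm it[Y_n-f_n(\rho)]/\sqrt n}
=\Tr\varrho^{1+\mathrm it/\sqrt n}\,\mathrm e^{\mathrm it(A_n+L_n)}
=\Bigl(\Tr\rho^{1+\mathrm it/\sqrt n}\,\mathrm e^{\mathrm ita/\sqrt n}\Bigr)^n+o(1).
\]
Now $\ln\rho+a=h$ and $\Tr\rho(\ln\rho)a=\Tr\rho\,a\ln\rho$. The trace in brackets is therefore $1-t^2V(\rho)/(2n)+O(n^{-3/2})$, and L\'evy's continuity theorem completes the proof.
\end{proof}

\subsection{Recovering the Gaussian term}

\begin{theorem}\label{thm:main}
Let $(\F_n)$ satisfy Assumption~\ref{ass}, and let $\rho$ be a faithful state.
\begin{enumerate}
\item Suppose that $f$ is differentiable at $\rho$, as is the case for almost every $\rho$. Then there is a set $I\subset\mathbb N$ of density one such that, for all $\eps\in(0,1)$,
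\[
\DHe(\rho\on|\F_n)=f_n(\rho)+\sqrt{nV(\rho)}\,\Phi^{-1}(\eps)+o(\sqrt n)\qquad(n\to\infty,\ n\in I).
\]
\item Without assuming differentiability, the following are equivalent:
\begin{itemize}
\item[(i)] $f_n(\rho)=nf(\rho)+o(\sqrt n)$.
\item[(ii)] There is $W\ge0$ such that, for all $\eps\in(0,1)$,
\[
\DHe(\rho\on|\F_n)=nf(\rho)+\sqrt{nW}\,\Phi^{-1}(\eps)+o(\sqrt n)\qquad(n\to\infty).
\]
\end{itemize}
In this case $f$ is differentiable at $\rho$, and $W=V(\rho)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Let $I$ be any regular set and $Y_n$ as in Prop.~\ref{prop:clt}. If $z<\sqrt{V(\rho)}\,\Phi^{-1}(\eps)$, then $\mathbb P(Y_n<f_n(\rho)+z\sqrt n)$ converges along $I$ to a number smaller than $\eps$. Thm.~\ref{thm:oneshot}(a), with a fixed small $\delta$ and $c=c_n$, gives $\DHe\ge f_n(\rho)+z\sqrt n-O(\ln n)$. If $z>\sqrt{V(\rho)}\,\Phi^{-1}(\eps)$, Thm.~\ref{thm:oneshot}(b) gives $\DHe\le f_n(\rho)+z\sqrt n+O(1)$ in the same way. So the expansion holds along every regular set, and Lemma~\ref{lem:density} supplies one of density one.

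(b) If (i) holds, then Prop.~\ref{prop:diff} allows us to use the preceding argument with $I=\mathbb N$. This proves (ii) with $W=V(\rho)$.

Conversely, assume (ii). Let $Y_n'$ be the log-likelihood from Prop.~\ref{prop:var}, and put $Z_n=[Y_n'-nf(\rho)]/\sqrt n$. Fix $\eps$ and $\delta>0$. If $z>\sqrt W\,\Phi^{-1}(\eps)$, then (ii) and Thm.~\ref{thm:oneshot}(a) force $\mathbb P(Z_n<z)>\eps-\delta$ for large $n$. If $z<\sqrt W\,\Phi^{-1}(\eps)$, then Thm.~\ref{thm:oneshot}(b) forces $\mathbb P(Z_n\le z)<\eps+2\delta$ for large $n$. Hence $Z_n$ converges in distribution to a centred normal variable of variance $W$. The $Z_n$ are thus tight, and their variances are bounded, so their second moments are bounded. They are therefore uniformly integrable, and $\mathbb EZ_n\to0$. Since $\mathbb EZ_n=[b_n+O(1)]/\sqrt n$, this is (i).
\end{proof}

\begin{corollary}\label{cor:polar}
Suppose in addition that for all $n,m$ and all positive $X,X'$,
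\begin{equation}\label{eq:polar}
\max_{\nu\in\F_{n+m}}\Tr\nu(X\otimes X')\le\max_{\nu\in\F_n}\Tr\nu X\;\max_{\nu\in\F_m}\Tr\nu X'.
\end{equation}
Then $f$ is differentiable at every faithful $\rho$, and for all $\eps\in(0,1)$,
\[
\DHe(\rho\on|\F_n)=nf(\rho)+\sqrt{nV(\rho)}\,\Phi^{-1}(\eps)+o(\sqrt n)\qquad(n\to\infty).
\]
\end{corollary}
\begin{proof}
Condition \eqref{eq:polar} is the polar condition of \cite{FFF}. It is shown there that the measured relative entropy from $\rho\on$ to $\F_n$ is then superadditive and within $O(\ln n)$ of $f_n(\rho)$, so that $b_n=O(\ln n)$. Apply Thm.~\ref{thm:main}(b).
\end{proof}

This covers arbitrarily varying sources, where $\F_n$ is the convex hull of the products of elements of $\F_1$. It also covers the output states of the tensor powers of a channel with arbitrary entangled inputs, provided that some output is faithful.

\begin{corollary}\label{cor:ent}
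Let $\F_n$ be the separable states of $n$ copies of a bipartite system. Let $k_\eps(n)$ be the largest Schmidt rank of a maximally entangled state that a non-entangling channel can produce from $\rho\on$ with overlap at least $1-\eps$. For almost every $\rho$, there is a set of integers of density one along which, for all $\eps\in(0,1)$,
\[
\ln k_\eps(n)=f_n(\rho)+\sqrt{nV(\rho)}\,\Phi^{-1}(\eps)+o(\sqrt n).
\]
\end{corollary}
\begin{proof}
We recall why $k_\eps(n)=\lfloor\exp\DHe(\rho\on|\F_n)\rfloor$, cf.\ \cite{BD}. Separable states have overlap at most $1/k$ with a maximally entangled state of rank $k$, so pulling back its projection under the channel gives an admissible test with type II error at most $1/k$. Conversely, given such a test, prepare the maximally entangled state on acceptance and its normalized orthogonal complement otherwise. This channel is non-entangling, because isotropic states with overlap at most $1/k$ are separable. Now apply Thm.~\ref{thm:main}(a).
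\end{proof}

\subsection{Limits of the expansion}\label{sec:examples}

The restrictions on centering, differentiability and blocklength are needed already for $\M=\mathbb C^2$. For a binary word $x$, let $v(x)=(v_0,v_1)$ count its zeros and ones, and write $|v|=v_0+v_1$. Let $g\colon\mathbb N_0^2\to[0,\infty)$ be subadditive with $g(0)=0$, and suppose that $g$ changes by at most $1$ when one coordinate changes by $1$. Put $z(0)=1/4$, $z(1)=4$, and
\[
Z(x)=\mathrm e^{g(v(x))/10}\prod_iz(x_i),\qquad
\F_n=\bigl\{\sigma:\ \mathbb E_\sigma Z(x_U)\le1\ \text{for all }U\subset\{1,\dots,n\}\bigr\},
\]
where $x_U$ is the subword indexed by $U$. For $\tau=(0.99,0.01)$ we have $\mathrm e^{1/10}\,\mathbb E_\tau z\le1/2$, and hence $\mathbb E_{\tau\on}Z(x_U)\le1/2$ for nonempty $U$. Since $Z(xx')\le Z(x)Z(x')$, Assumption~\ref{ass} holds.

\begin{lemma}\label{lem:example}
Suppose that $\mathrm e^{1/10}\,\mathbb E_\rho[1/z]<1$, and let $\mathbb P=\rho\on$. For fixed $\eps$ and $\delta>0$, all large $n$ and all $y$,
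\begin{align*}
\mathbb P(\ln Z<y)\le\eps\ &\Longrightarrow\ \DHe(\rho\on|\F_n)\ge y,\\
\mathbb P(\ln Z\le y)\ge\eps+2\delta\ &\Longrightarrow\ \DHe(\rho\on|\F_n)\le y+\ln(2/\delta).
\end{align*}
\end{lemma}
\begin{proof}
The first implication is Markov's inequality for the test $\{\ln Z\ge y\}$. For the second, let $\Omega$ be the set of words on which the empirical mean of $\mathrm e^{1/10}/z$ is at most $1$. Then $\mathbb P(\Omega)\to1$. We have
\[
Z(x_U)\le Z(x)\prod_{i\notin U}\frac{\mathrm e^{1/10}}{z(x_i)} .
\]
For $x\in\Omega$, Maclaurin's inequality therefore shows that the mean of $Z(x_U)$ over all $U$ of a given size is at most $Z(x)$. So the permutation invariant measure $\nu=1_\Omega\,\mathbb P/(2Z)$ satisfies $\int Z(x_U)\dd\nu\le1/2$ for every $U$. The case $U=\emptyset$ bounds its total mass $|\nu|$ by $1/2$, and it follows that $\nu+(1-|\nu|)\tau\on\in\F_n$. For large $n$, an admissible test has $\mathbb P$-mass at least $\delta$ on $\Omega\cap\{\ln Z\le y\}$, and so it has $\nu$-mass at least $\delta\mathrm e^{-y}/2$.
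\end{proof}

The state $\rho=(1/8,7/8)$ and all nearby states satisfy the hypothesis. With $\mu=\frac34\ln4$ and $m=v_1-7n/8$,
\[
\ln Z=n\mu+m\ln16+g(v)/10 ,
\]
and under $\rho\on$ the variable $m/\sqrt n$ is asymptotically normal with variance $7/64$.

\begin{example}\leavevmode
\begin{enumerate}
\item (Slow regularization) Let $g(v)=|v|^{3/4}$. Lemma~\ref{lem:example} gives $\DHe=n\mu+n^{3/4}/10+O(\sqrt n)$. Hence $f(\rho)=\mu$, and $f_n$ cannot be replaced by $nf$ in \eqref{eq:window} or \eqref{eq:main}.

\item (An exceptional state) Let $g(v)=|v_1-7v_0|/8$, which equals $|m|$. As $u\mapsto u\ln16+|u|/10$ is increasing, Lemma~\ref{lem:example} gives
\begin{equation}\label{eq:kink}
\DHe=n\mu+\frac{\sqrt{7n}}8\Bigl[\Phi^{-1}(\eps)\ln16+\frac{|\Phi^{-1}(\eps)|}{10}\Bigr]+o(\sqrt n).
\end{equation}
The bracket is not affine in $\Phi^{-1}(\eps)$. So no Gaussian expansion holds along any infinite set of blocklengths, whatever the centering.

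\item (Exceptional blocklengths) Put $N_k=8^{5^k}$ and $u_k=(N_k/8,7N_k/8)$, and define
\[
g(v)=\min\bigl\{|u|^{3/4}+|w|+r:\ v+w=u+u_{k_1}+\dots+u_{k_r},\ u,w\in\mathbb N_0^2,\ r\ge0\bigr\}.
\]
Adding representations shows that $g$ is subadditive, and adding a unit vector to $u$ or to $w$ gives the required bound on its increments. Since $g(v)\le|v|^{3/4}$, Lemma~\ref{lem:example} and Thm.~\ref{thm:window} give $f(\rho')=\mathbb E_{\rho'}\ln z$ for all $\rho'$ near $\rho$. In particular $f$ is differentiable at $\rho$.

Now let $|v|=n=N_k$ with $k$ large and $|m|\le n^{3/5}$, so that $v=u_k+(-m,m)$. Using $u_k$ once gives $g(v)\le|m|+|m|^{3/4}+1$. A representation with some $k_i\ge k$ has $|w|\ge|m|$. Any other representation has $n\le|u|+rn^{1/5}$, and so costs more than $n^{3/5}$. Thus $g(v)=|m|+o(\sqrt n)$, and \eqref{eq:kink} holds along $n=N_k$.
\end{enumerate}
\end{example}

\section{Estimates for product states}\label{sec:technical}

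It remains to prove the linearization lemma used in Prop.~\ref{prop:clt} and the moment bound used in Thm.~\ref{thm:window}.

\subsection{Linearization}

The decomposition in the following proof is the Hilbert space form of Hoeffding's decomposition of a symmetric statistic \cite{Hoe}.

\begin{lemma}\label{lem:linear}
Let $\rho$ be faithful, and let $L_n\in\M\on$ be permutation invariant, with $n$ ranging over an infinite set. Suppose that for every local sequence $(\rho_n)$,
\begin{itemize}
\item[(i)] $\Tr\rho_n\on L_n\to0$, and
\item[(ii)] there are operators $L_n'$ with $\|L_n-L_n'\|_{\rho_n\on}\to0$ and $\sup_n|L_n'|_{\rho_n}<\infty$.
\end{itemize}
Then $\|L_n\|_{\rho_n\on}\to0$ for every local sequence.
\end{lemma}
\begin{proof}
Fix a local sequence, and put $\xi_n=\rho_n^{1/2}$ and $\zeta_n=L_n\xi_n\on$. The vectors $\zeta_n$ are bounded by (i), (ii) and \eqref{eq:ES}. Let $\Pi_k$ be the eigenprojection of $\mathsf N_{\rho_n}$ for the eigenvalue $k$. By (ii),
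\[
\limsup_n\sum_{k>k_0}\|\Pi_k\zeta_n\|_2^2\le C/k_0 ,
\]
and $\Pi_0\zeta_n\to0$ by (i). It suffices to show that $\Pi_k\zeta_n\to0$ for each fixed $k\ge1$.

Consider the symmetric $k$-linear form
\[
\theta_n(x_1,\dots,x_k)=\binom nk^{1/2}\Tr\bigl[(x_1\otimes\dots\otimes x_k\otimes\rho_n^{\otimes(n-k)})L_n\bigr]
\]
on the traceless elements of $\M$. If $(w_\alpha)$ is an orthonormal basis of $\xi_n^\perp$, then the operators $x_\alpha=\xi_nw_\alpha^*$ are traceless with norm at most $1$. Permutation invariance gives
\[
\|\Pi_k\zeta_n\|_2^2=\sum_{\alpha_1,\dots,\alpha_k}|\theta_n(x_{\alpha_1},\dots,x_{\alpha_k})|^2 ,
\]
a sum of at most $d^{2k}$ terms. By linearity and polarization, it is enough to prove $\theta_n(x_n,\dots,x_n)\to0$ for every bounded sequence of traceless selfadjoint $x_n$.

For such a sequence and large $n$, the vectors $y_n=x_n\xi_n^{-1}$ are bounded and orthogonal to $\xi_n$. The polynomials
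\[
p_n(z)=\Tr\bigl[(\rho_n+zx_n/\sqrt n)\on L_n\bigr]=\bigl\langle(\xi_n+\bar zy_n/\sqrt n)\on,\zeta_n\bigr\rangle
\]
therefore satisfy $|p_n(z)|\le C\mathrm e^{C|z|^2}$ on $\mathbb C$. For real $z$ they tend to zero by (i). By Vitali's theorem they tend to zero locally uniformly, and so each Taylor coefficient tends to zero. The coefficient of $z^k$ is $\binom nk^{1/2}n^{-k/2}\,\theta_n(x_n,\dots,x_n)$, and the prefactor converges to $(k!)^{-1/2}$.
\end{proof}

\subsection{Exponential moments}\label{sec:moments}

\begin{proposition}\label{prop:moments}
There are $s_0,C_0>0$, depending only on $\ell$, such that
\[
\Tr(\rho\on)^{1-s}\sigma^s\le\exp\bigl[-sf_n(\rho)+C_0s^2n\bigr]
\]
for all states $\rho$, all $\sigma\in\F_n$ and $0<s\le s_0$.
\end{proposition}
\begin{proof}
All constants depend only on $\ell$, and by continuity we need only consider faithful $\sigma$. Put $\varrho=\rho\on$. The Cauchy--Schwarz inequality for the distribution defining $Y$ gives
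\[
\Tr\varrho^{1-s}\sigma^s\le(\Tr\rho^{1-2s})^{n/2}(\Tr\varrho\,\sigma^{2s})^{1/2}.
\]
By Taylor's theorem, $\ln\Tr\rho^{1-2s}\le2sS(\rho)+Cs^2$ for $s\le1/4$, uniformly in $\rho$. So it suffices to prove, for small $s$, that
\begin{equation}\label{eq:mgf}
\ln\Tr\varrho\,\sigma^s\le-s[f_n(\rho)+nS(\rho)]+Cs^2n .
\end{equation}

We interpolate one copy at a time, as in martingale proofs of concentration. The maps $\E_j(X)=\Tr_j(\rho_{(j)}X)$ are unital, completely positive and preserve expectations in $\varrho$. For $0\le j\le n$ and $X>0$, put
\[
\Psi_j(X)=\Tr\varrho\ln\bigl[\E_{j+1}\cdots\E_n(X^s)\bigr].
\]
These functions are monotone and concave, and $\Psi_j(uX)=\Psi_j(X)+s\ln u$. Let $a_j$ be the supremum of $\Psi_j$ over the faithful elements of $\F_n$. The left-hand side of \eqref{eq:mgf} is at most $a_0$, and $a_n=-s[f_n(\rho)+nS(\rho)]$. It remains to show that $a_{j-1}\le a_j+Cs^2$.

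Choose a faithful $\sigma\in\F_n$ with $\Psi_{j-1}(\sigma)\ge a_{j-1}-s^2$, and put
\[
X_\lambda=\sigma+\lambda(\Tr_j\sigma)\tau_{(j)},\qquad\Gamma(\lambda)=\Psi_{j-1}(X_\lambda)-\Psi_j(X_\lambda).
\]
Since $X_\lambda\ge\sigma$ and $X_\lambda/(1+\lambda)\in\F_n$, we have
\begin{equation}\label{eq:step}
a_{j-1}\le\Psi_{j-1}(X_s)+s^2\le a_j+\Gamma(s)+2s^2 .
\end{equation}
For $\lambda\in[s,1]$, let $B=\E_{j+1}\cdots\E_n(X_\lambda^s)$ and $\bar B=\E_j(B)$. By \eqref{eq:dom},
\[
\lambda\mathrm e^{-\ell}\Tr_j\sigma\le X_\lambda\le2\mathrm e^\ell\Tr_j\sigma .
\]
Take the $s$-th power and apply the maps $\E_i$. Then $B$ and $\bar B$ lie between the same two multiples of one operator, so the spectrum of $Q=\bar B^{-1/2}B\bar B^{-1/2}$ lies in $[\mathrm e^{-\eta},\mathrm e^\eta]$, where
\[
\eta=s\Lambda,\qquad\Lambda=\ln(2\mathrm e^{2\ell}/\lambda).
\]
For small $s$ we have $\eta\le1$ on the whole interval $[s,1]$.

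We first bound $\Gamma(1)$. From $\E_j(Q)=\1$ and $Q+Q^{-1}\le2\cosh\eta$ we get $\E_j(B^{-1})\le(2\cosh\eta-1)\bar B^{-1}$. The operator Jensen inequality and monotonicity of the logarithm give
\[
-\E_j(\ln B)\le\ln\E_j(B^{-1})\le\ln(2\cosh\eta-1)-\ln\bar B .
\]
Taking expectations at $\lambda=1$ shows that $\Gamma(1)\le2\eta^2\le Cs^2$.

Next we bound $\Gamma'=q-r$, where $q$ and $r$ are the derivatives in $\lambda$ of $\Psi_{j-1}(X_\lambda)$ and $\Psi_j(X_\lambda)$. Concavity and the choice of $\sigma$ give
\[
q\le\lambda^{-1}[\Psi_{j-1}(X_\lambda)-\Psi_{j-1}(\sigma)]\le\lambda^{-1}(s\lambda+s^2)\le2s .
\]
For $\lambda'>\lambda$ we have $X_\lambda\le X_{\lambda'}\le(\lambda'/\lambda)X_\lambda$, so $\dot B=\mathrm dB/\mathrm d\lambda$ satisfies $0\le\dot B\le(s/\lambda)B$. Since $\bar B$ acts as the identity on the $j$-th factor, \eqref{eq:J} yields
\[
q=\int_0^\infty\|\dot B^{1/2}(\bar B+u)^{-1}\|_\varrho^2\dd u,\qquad
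r=\int_0^\infty\|\dot B^{1/2}(B+u)^{-1}\|_\varrho^2\dd u .
\]
Moreover $\|B^{-1/2}(\bar B-B)\bar B^{-1/2}\|\le\mathrm e^{\eta/2}(\mathrm e^\eta-1)\le3\eta$. By the resolvent identity,
\[
\|\dot B^{1/2}[(B+u)^{-1}-(\bar B+u)^{-1}]\|_\varrho\le3\eta\sqrt{s/\lambda}\;\|\bar B^{1/2}(\bar B+u)^{-1}\|_\varrho ,
\]
and the square of the last norm integrates to $1$. Thus $\sqrt r\le\sqrt q+3\eta\sqrt{s/\lambda}$. Using $q\le2s$ and $s\le\sqrt\lambda$, we obtain
\[
r-q\le9s^2(\Lambda+\Lambda^2)\lambda^{-1/2}.
\]
As $(\Lambda+\Lambda^2)\lambda^{-1/2}$ is integrable on $(0,1)$, it follows that $\Gamma(s)=\Gamma(1)+\int_s^1(r-q)\dd\lambda\le Cs^2$. Inserting this into \eqref{eq:step} completes the proof.
\end{proof}

Equivalently, the Petz R\'enyi divergence of order $1-s$ from $\rho\on$ to $\F_n$ is at least $f_n(\rho)-C_0sn$. Its regularization therefore converges to $f(\rho)$ at a linear rate as $s\searrow0$. This is a quantitative form of the continuity property discussed in \cite{Gap}.

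\end{document}
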